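# Gaussian fluctuations of uniformly random Lipschitz functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the covariance of a uniformly distributed real-valued Lipschitz function on the $d$-dimensional lattice is bounded by a constant multiple of the covariance of the Gaussian free field. In particular, the surface is localized for $d\ge3$. For every $d\ge 2$, the infinite-volume surface of slope zero has the Gaussian free field as its scaling limit. The proof is based on the derivative of the reflected Brownian flow in the polytope of Lipschitz functions and on a percolation argument for conditional probabilities.

## 1. Introduction

This article concerns a real function $\varphi$ on a part of $\mathbb Z^d$, $d\ge2$, chosen uniformly among all functions that change by at most $1$ along each edge. This is the random surface with the *hammock potential*. Theorem 3.1 bounds its fluctuations by those of the lattice Gaussian free field, on tori and with zero boundary values. So the variance of the height is bounded for $d\ge3$ and at most logarithmic for $d=2$. Theorem 4.1 says that, in infinite volume, the rescaled surface converges to the Gaussian free field.

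The problem goes back to Brascamp, Lieb and Lebowitz [BLL]. They studied surfaces with density proportional to $\exp(-\sum_eV(\nabla\varphi(e)))$, expected localization in dimensions $d\geq 3$ for very general $V$, and singled out the hammock potential, which is $0$ on $[-1,1]$ and $+\infty$ elsewhere. Gaussian scaling limits for models of this kind are among the open problems in [Sh] and [Sc]. The difficulty is that the standard tools use the weights $V''(\nabla\varphi(e))$, and here these weights vanish almost surely.

We first describe the method informally. The Lipschitz functions form a convex polytope $P$, and the uniform distribution is stationary for reflected Brownian motion $X$ in $P$. Burdzy [Bu] proved that, in a smooth domain, the derivative $\mathcal A_t$ of the reflected flow in its starting point is a multiplicative functional. Its factors are exponentials of the shape operator and, at the ends of excursions, projections on tangent spaces. Polyhedral versions are in [DZ, An].

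The facets of $P$ are flat, so only the projections remain. The projection on the facet $\{\varphi_x-\varphi_y=1\}$ replaces the coordinates $v_x$ and $v_y$ of a vector by their average. Hence $\mathcal A_t$ is the transition matrix of a random walk on the lattice which can cross an edge only when that edge is tight. The covariances of an observable $G$ are then encoded by the vector field
$$u(\varphi)=\int_0^\infty \mathbf E^\varphi\big[\mathcal A_t^*\,DG(X_t)\big]\,dt. \tag{1.1}$$
This field satisfies $u_x=u_y$ whenever $\{x,y\}$ is tight. We call fields with this property *tangent*.

The class of tangent fields is preserved when one function is applied to all coordinates. This gives a maximum principle, which carries our estimates across regions where the surface is almost rigid. It also provides the test fields for the central limit theorem. Since $P$ is not smooth, we construct $u$ from a Neumann problem. Formula (1.1) is the source of the argument, but no proof below depends on it.

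For uniformly convex $V$, the variance bound is in [BLL]. The scaling limit was proved by Naddaf and Spencer [NS], using the representation of Helffer and Sjöstrand [HS], of which (1.1) is the hard-constraint analogue. See also [GOS], and [AT] for unbounded $V''$. Deuschel and Zambotti [DZ] obtained a random walk representation from a reflected flow for a surface above a wall.

Upper bounds without uniform convexity are due to Magazinov and Peled [MaP] ($V$ convex, $V''>0$ a.e.), Dario [Da] ($V$ convex with polynomial growth) and Sellke [Se] (a lower bound on $V'$). These results exclude the hammock potential. Peled [Pe] proved localization of integer-valued Lipschitz functions in high dimensions. For our model, Miłoś and Peled [MiP] proved a logarithmic lower bound for $d=2$, which Theorem 3.1 matches. We know of no earlier proof of either of our theorems.

We borrow the rarity of almost tight edges from [MiP, CP]. Dario [Da] already used the motion of the environment to overcome vanishing weights. Section 4 follows the general plan of [NS], with correctors in the sense of [PV] and Stein's characterization of the normal law. The main new step is Lemma 3.4. We do not treat non-zero slopes, or scaling limits in domains with boundary.

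## 2. Preliminaries

### 2.1. General notation

Constants $c_1,c_2,\dots$ are positive and finite, and are renumbered in each proof. They depend only on $d$, unless they occur in a statement involving test functions.

Graph distance is denoted $\mathbf d$, and $B(x,r)=\{z:\mathbf d(x,z)\le r\}$. We let $\Lambda_R=[-R,R]^d\cap\mathbb Z^d$. Two sites are $*$-adjacent if their $\ell^\infty$ distance is $1$. For an edge $e=(x,x+e_i)$ we write $\nabla\varphi(e)=\nabla_i\varphi(x)=\varphi_{x+e_i}-\varphi_x$. The edge is *tight* if $|\nabla\varphi(e)|=1$ and *$\varepsilon$-tight* if $|\nabla\varphi(e)|>1-\varepsilon$.

The symbols $D=(D_y)_y$, $\operatorname{div}$ and $\Delta$ refer to differentiation in the variables $\varphi_y$. The norm in $L^p$ of the underlying probability measure is $\|\cdot\|_p$.

### 2.2. Convex geometry

Let $P$ be a bounded convex polytope with non-empty interior and diameter $\varrho$ in an $m$-dimensional Euclidean space. In this subsection, $\mathbf E$ is the average over $P$. By [PW, Be],
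$$\operatorname{Var} g\le\varrho^2\,\mathbf E|Dg|^2,\qquad g\in H^1(P). \tag{2.1}$$
If $w\in H^1(P;\mathbb R^m)$ has zero normal trace on every facet, then
$$\mathbf E[g\operatorname{div}w]=-\mathbf E[w\cdot Dg],\qquad g\in C^1(P). \tag{2.2}$$

**Lemma 2.1.** *Suppose that $w\in H^1(P;\mathbb R^m)$ has zero normal trace.*

(i) $\mathbf E|w|^2\le2m\varrho^2\,\mathbf E|Dw|^2$.

(ii) *If $w$ is bounded, then* $\mathbf E(\operatorname{div}w)^2=\mathbf E\operatorname{tr}((Dw)^2)\le\mathbf E|Dw|^2$.

*Proof.* (i) Fix $\varphi^0\in P$. By (2.2), $\mathbf Ew=-\mathbf E[(\varphi-\varphi^0)\operatorname{div}w]$, so $|\mathbf Ew|^2\le m\varrho^2\mathbf E|Dw|^2$. Apply (2.1) to each component of $w$ and add.

(ii) Faces of codimension at least two have zero capacity. Since $w$ is bounded, multiplying it by logarithmic cutoffs approximates it in $H^1$ by fields vanishing near those faces. Use a partition of unity, and approximate the normal component near each facet in $H^1_0$. This reduces the claim to smooth $w$ with $w\cdot\mathbf n=0$ on the facets.

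For such $w$, the difference of the two integrands is the divergence of $w\operatorname{div}w-(w\cdot D)w$. The normal component of this field vanishes on each facet, because $\mathbf n$ is constant there and $w\cdot D$ is a tangential derivative. $\square$

### 2.3. Probability

We consider two finite-volume settings. In both, $\varphi$ is uniformly distributed on the polytope $P$ of functions with $|\nabla\varphi(e)|\le1$ for all $e$.

**(T)** The sites form the torus $(\mathbb Z/L\mathbb Z)^d$, with $L\ge4$ even, and $\varphi$ is defined modulo constants. We identify $P$ with its mean-zero slice, and extend functions on $P$ so that they are invariant under adding constants. All sites are called *free*.

**(Z)** A finite set $U\subset\mathbb Z^d$ with connected complement is given. Its sites are *free*. The other sites are *pinned*, and $\varphi=0$ on them.

For a finite set $\Lambda$, let $\mathcal F_\Lambda$ be the $\sigma$-field generated by the differences of $\varphi$ between sites *outside* $\Lambda$. Given $\mathcal F_\Lambda$, the free values in $\Lambda$ are uniform on a polytope, the *section over $\Lambda$*. The section over a free site $y$ is an interval of length at most $2$, called a *$y$-segment*.

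An integrable function $g$ is *regular* if, for each free $y$, it agrees a.e. on almost every $y$-segment with an absolutely continuous function, and the derivative $D_yg$ is integrable. A *tangent field* is a family $v=(v_x)$ of regular functions, equal to zero at pinned sites, with the following property. For each edge $\{x,y\}$ with $y$ free, on almost every $y$-segment, $v_x-v_y$ vanishes at any endpoint where $\{x,y\}$ is tight. The *energy* of $v$ is
$$Q(v)=\sum_x\mathbf E|Dv_x|^2 .$$

Suppose that $Q(v)<\infty$. By the characterization of Sobolev spaces through absolute continuity on lines, each $v_x$ belongs to $H^1$ of almost every section. Moreover, $v_x$ and $v_y$ have the same trace on a facet where $\{x,y\}$ is tight.

**Lemma 2.2.** *Let $G\in C^1(P)$. Let $\psi$ be the mean-zero solution of $-\Delta\psi=G-\mathbf EG$ in $P$ with Neumann boundary conditions. Then $u=D\psi$ is a tangent field and*
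$$\operatorname{Cov}(G,H)=\mathbf E[u\cdot DH]\quad\text{for } H\in C^1(P),\qquad Q(u)=\operatorname{Var}G .$$

*Proof.* Solutions of the Neumann problem in a bounded convex domain, with data in $L^2$, belong to $H^2$ [Gr, Theorem 3.2.1.3]. The boundary condition on a facet where $\{x,y\}$ is tight reads $u_x=u_y$. The first identity is the weak form of the equation.

Truncate all the functions $u_x$ at the levels $\pm M$, and in setting (T) subtract the average over $x$. The resulting fields are bounded, have zero normal trace, and converge to $u$ in $H^1$ as $M\to\infty$. Since $Du$ is symmetric, Lemma 2.1(ii) gives $\mathbf E(\Delta\psi)^2=Q(u)$. $\square$

**Lemma 2.3.** *For every $\delta>0$ there is $\varepsilon=\varepsilon(d,\delta)>0$ such that, in both settings, any $k$ distinct edges are all $\varepsilon$-tight with probability at most $\delta^k$.*

*Proof.* Cohen-Alloro and Peled [CP] proved this on every finite connected graph, with zero values on a non-empty set of vertices and with $\varepsilon$ depending only on $\delta$ and the maximal degree. This covers both settings. We recall the short argument for (T), which follows [MiP].

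The measure is reflection positive with respect to hyperplanes of sites. Call a unit cube marked if it has an $\varepsilon$-tight edge. By the chessboard estimate [Bi], $j$ given cubes are all marked with probability at most $q^{j/L^d}$, where $q$ is the probability that every cube is marked.

There are $m=(L/2)^d$ disjoint cubes. Choose one edge in each, and extend these edges to a spanning tree. Using the gradients along the tree as coordinates, we see that the chosen edges are $\varepsilon$-tight on a set of volume at most $\varepsilon^m2^{L^d}$. In these coordinates $P$ has volume at least $1$. Thus $q\le(d2^{d-1}\varepsilon)^m2^{L^d}$. Finally, $k$ edges require at least $k/(d2^{d-1})$ marked cubes, which can be specified in advance. $\square$

## 3. Gaussian upper bound for the variance

Let $\mathcal G$ be the inverse of the non-negative graph Laplacian. It acts on mean-zero functions in setting (T), and has zero boundary conditions outside $U$ in setting (Z).

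**Theorem 3.1.** *There is $C=C(d)$ such that, in both settings, every $C^1$ function $G$ of the variables $\nabla\varphi(e)$ satisfies*
$$\operatorname{Var}G\le C\sum_e\|\partial_eG\|_3^2. \tag{3.1}$$
*In particular, $\operatorname{Var}\sum_xf_x\varphi_x\le C\langle f,\mathcal Gf\rangle$, where $\sum_xf_x=0$ in setting* (T).

For $d\ge3$, it follows that $\operatorname{Var}\varphi_x$ in (Z) and $\operatorname{Var}(\varphi_x-\varphi_0)$ in (T) are bounded by a constant depending only on $d$. For $d=2$ we get the bound $c\log(2+\operatorname{diam}U)$ in (Z), and $c\log(2+\mathbf d(0,x))$ in (T).

The proof is divided into four lemmas. Their aim is to bound the lattice gradient of a tangent field by its energy.

Fix $\varepsilon_1$ as in Lemma 2.3 for $\delta_1=(8d)^{-2}$, with $1/\varepsilon_1$ an integer. Call a self-avoiding path *steep* if at least half of its edges are $\varepsilon_1$-tight. A union bound over paths and subsets of their edges gives
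$$\mathbf P(\text{some steep path of length } n\text{ starts at }x)\le(2d)^n2^n\delta_1^{n/2}=2^{-n}. \tag{3.2}$$

Let $s\ge12/\varepsilon_1$ be an integer, $r=8s/\varepsilon_1$, and $0<\varepsilon_2\le\varepsilon_1/8$. The values of $s$ and $\varepsilon_2$ will be fixed in Lemma 3.3, depending only on $d$. A site $x$ is *good* if

- (a) no edge inside $B(x,r)$ is $\varepsilon_2$-tight, and
- (b) no steep path of length $s$ or $r$ starts at $x$.

In setting (T), these notions will be used only when $L\ge80r$.

**Lemma 3.2.** *Let $\{a,b\}$ be an edge containing $x$, with $a$ free. Let*
$$A=\{\varphi_b\le\varphi_z\text{ for all neighbors }z\text{ of }a\}.$$
*There is $c_1>0$, depending only on $d$, $s$ and $\varepsilon_2$, such that for every cube $\Lambda\supset B(x,r)$,*
$$\mathbf P(A\mid\mathcal F_\Lambda)\ge c_1\mathbf P(x\text{ is good}\mid\mathcal F_\Lambda).$$

*Proof.* Suppose that $x$ is good for $\varphi$. If $B(x,s)$ has no pinned site, let $n=s$ and $h=\varphi_x$. Otherwise let $n=r$ and $h=0$; in this case $|\varphi_x|\le s=\varepsilon_1r/8$. If $\mathbf d(x,z)=n$, then (b) applied to a geodesic gives, in both cases,
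$$|\varphi_z-h|\le n-3\varepsilon_1n/8\le(1-\varepsilon_2)(n-3).$$

For $z\in B(x,n)$, put $t_z=(1-\varepsilon_2)(\mathbf d(x,z)-3)^+$. Let $\varphi'_z$ be the point of $[h-t_z,h+t_z]$ nearest to $\varphi_z$. Then $\varphi'=\varphi$ at distance $n$ from $x$ and at pinned sites, and $\varphi'=h$ on $B(x,3)$. By (a), $|\nabla\varphi'|\le1-\varepsilon_2$ inside $B(x,n)$.

Add $1/2$ to $\varphi'$ at the free neighbors of $a$ other than $b$. If $b$ is free, subtract $1/2$ at $b$. These sites lie in $B(x,2)$ and are pairwise non-adjacent. Now perturb the values at the $m$ free sites of $B(x,n-1)$ arbitrarily by at most $\varepsilon_2/4$. All functions obtained in this way, extended by $\varphi$, belong to $P\cap A$.

They fill a volume $(\varepsilon_2/2)^m$, while the section over $B(x,n-1)$ has volume at most $2^m$. Hence $\mathbf P(A\mid\mathcal F_{B(x,n-1)})\ge(\varepsilon_2/4)^m$ whenever $x$ is good. Take the conditional expectation given $\mathcal F_\Lambda$. $\square$

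Fix an edge $e$, and choose coordinates so that $e=(0,e_i)$. Let $R\ge20r$ be an integer, with $R\le L/4$ in setting (T). We write $\mathbf P_R$ and $\mathbf E_R$ for conditioning on $\mathcal F_{\Lambda_R}$.

Call $x$ *doubtful* if $\mathbf P_R(x\text{ is good})<1/2$. Let $\mathcal C$ consist of $0$, $e_i$, and all sites reached from them by $*$-paths whose subsequent vertices are doubtful. Put
$$E_R=\{\mathcal C\subset\Lambda_{R/2}\}.$$
Note that $\mathcal C$ is $\mathcal F_{\Lambda_R}$-measurable, so it does not change when $\varphi$ is resampled in $\Lambda_R$.

**Lemma 3.3.** *One can choose $s$ and $\varepsilon_2$, depending only on $d$, so that $\mathbf P(E_R^c)\le c_1e^{-c_2R}$.*

*Proof.* Partition the lattice into cubes of side $r$, called blocks. A block is *bad* if it contains a site that is not good. This is witnessed either by an $\varepsilon_2$-tight edge, or by the $\varepsilon_1$-tight edges of a steep path. The witness lies in the concentric cube of side $3r$. These larger cubes are disjoint for blocks whose indices are congruent modulo $4$.

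Let $\delta_2$ correspond to $\varepsilon_2$ in Lemma 2.3, and let
$$\beta=\max\big(d(3r)^d\delta_2,\;2r^d2^{-s}\big).$$
We can make $\beta$ arbitrarily small by taking first $s$ large and then $\varepsilon_2$ small.

If $m$ given congruent blocks are bad, then at least $m/2$ of them have witnesses of the same kind. By Lemma 2.3 and the count used in (3.2), this has probability at most $2^{m+1}\beta^{m/2}$. Any $k$ blocks include at least $k/4^d$ congruent ones. So we can fix $s$ and $\varepsilon_2$ such that $k$ given blocks are all bad with probability at most $p^k$, where $p=(4\cdot3^d)^{-4}$.

Let $k=\lfloor R/(4r)\rfloor$. On $E_R^c$, a $*$-path of doubtful sites leads from $\Lambda_2$ to the complement of $\Lambda_{R/2}$. Hence there is a self-avoiding $*$-path of $k$ blocks, starting at a block that meets $\Lambda_2$, in which every block contains a doubtful site. We choose it in an $\mathcal F_{\Lambda_R}$-measurable way.

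Each of its blocks is bad with $\mathbf P_R$-probability at least $1/2$. So, with $\mathbf P_R$-probability at least $1/3$, at least $k/4$ of them are bad. Taking expectations, and summing over all paths of blocks and all their subsets, we obtain
$$\tfrac13\mathbf P(E_R^c)\le2^d\,3^{dk}\,2^k\,p^{k/4}=2^d2^{-k}.\qquad\square$$

**Lemma 3.4.** *For every tangent field $v$ of finite energy,*
$$\mathbf E\big[\mathbf 1_{E_R}(\nabla v(e))^2\big]\le c_1R^{c_2}\sum_{x\in\Lambda_R}\mathbf E|Dv_x|^2 .$$

*Proof.* We work conditionally on $\mathcal F_{\Lambda_R}$, on the event $E_R$. Put $\mathcal E=\sum_{x\in\Lambda_R}\mathbf E_R|Dv_x|^2$. A section over any subset of $\Lambda_R$ has dimension at most $c_3R^d$ and squared diameter at most $c_3R^{d+2}$.

*Step 1.* Suppose that $x\in\Lambda_{R/2+1}$ is not doubtful, and that the edge $\{a,b\}$ contains $x$. We will show that $g=v_a-v_b$ satisfies
$$\mathbf E_Rg^2\le c_4R^{d+2}\mathcal E. \tag{3.3}$$
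If both endpoints are pinned then $g=0$, so we may assume that $a$ is free.

The event $A$ of Lemma 3.2 does not involve $\varphi_a$, so it is a union of $a$-segments. At the upper endpoint of such a segment we have $\varphi_a=\varphi_b+1$, and therefore $g=0$. Integration along the segments gives
$$\mathbf E_R[g^2\mathbf 1_A]\le4\,\mathbf E_R(D_ag)^2.$$
By Lemma 3.2, $\mathbf P_R(A)\ge c_5$. We also have
$$\mathbf P_R(A)(\mathbf E_Rg)^2\le2\,\mathbf E_R[g^2\mathbf 1_A]+2\,\mathbf E_R(g-\mathbf E_Rg)^2.$$
These estimates and (2.1) imply (3.3).

*Step 2.* Let $S$ be the complement of the infinite component of $\mathbb Z^d\setminus\mathcal C$. Let $\Gamma$ be the set of sites outside $S$ that are $*$-adjacent to $\mathcal C$. The exterior $*$-boundary of a finite $*$-connected set is connected by nearest-neighbor edges ([Ke, Lemma 2.23]; see also [Ti]). Thus $\Gamma$ is connected.

No site of $\Gamma$ is doubtful, by the definition of $\mathcal C$. Every site outside $S$ that is adjacent to $S$ belongs to $\Gamma$. Put
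$$m^+=\max_{z\in\Gamma}v_z,\qquad m^-=\min_{z\in\Gamma}v_z.$$
Summing (3.3) over the edges of $\Gamma$ yields
$$\mathbf E_R(m^+-m^-)^2\le c_6R^{c_7}\mathcal E. \tag{3.4}$$

If $S$ contains a pinned site then so does $\Gamma$, because the pinned set is connected and infinite. In that case $m^-\le0\le m^+$.

*Step 3.* For $x\in S$, let $w_x=(v_x-m^+)^+$. By the last remark, $w_x=0$ at pinned sites. Condition further on $\mathcal F_S$, which is legitimate because $S$ is $\mathcal F_{\Lambda_R}$-measurable. Regard $w$ as a vector field on the section over $S$.

On a facet where an edge $\{x,y\}\subset S$ is tight, we have $w_x=w_y$. On a facet where $\{x,z\}$ is tight, with $x\in S$ and $z\notin S$, we have $v_x=v_z\le m^+$, so $w_x=0$. Thus $w$ has zero normal trace. Since $|Dw_x|\le|Dv_x|+\sum_{z\in\Gamma}|Dv_z|$, Lemma 2.1(i) gives
$$\mathbf E_R\sum_{x\in S}w_x^2\le c_8R^{c_9}\mathcal E. \tag{3.5}$$
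The same bound holds for $w'_x=(m^--v_x)^+$.

Both endpoints of $e$ are in $S$, so $|\nabla v(e)|\le m^+-m^-+|w|+|w'|$. We combine (3.4) and (3.5), and take expectations. $\square$

**Lemma 3.5.** *For every tangent field $v$ of finite energy and every edge $e$,*
$$\|\nabla v(e)\|_{3/2}^2\le c_1\sum_xe^{-c_2\mathbf d(x,e)}\,\mathbf E|Dv_x|^2 .$$

*Proof.* Let $H_R$ be the event that $R$ is the smallest admissible integer for which $E_R$ holds. By Lemma 3.3, $\mathbf P(H_R)\le c_3e^{-c_4R}$. Hölder's inequality and Lemma 3.4 give
$$\|\mathbf 1_{H_R}\nabla v(e)\|_{3/2}\le\mathbf P(H_R)^{1/6}\|\mathbf 1_{E_R}\nabla v(e)\|_2\le c_5e^{-c_6R}\Big(\sum_{x\in\Lambda_R}\mathbf E|Dv_x|^2\Big)^{1/2}.$$
Sum over $R$ and apply the Cauchy–Schwarz inequality. This proves the lemma in setting (Z), where some $E_R$ holds a.s.

In setting (T), the event that no $E_R$ holds has probability at most $c_7e^{-c_8L}$. This is trivially true when $L<80r$. Lemma 2.1(i), applied on $P$ to $v$ minus its average over $x$, gives $\|\nabla v(e)\|_2^2\le c_9L^{c_{10}}Q(v)$. So this event contributes at most $c_{11}e^{-c_{12}L}Q(v)$ to the squared norm. That is of the required form, because $\mathbf d(x,e)\le dL$. $\square$

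*Proof of Theorem 3.1.* Let $u$ be as in Lemma 2.2. Summing Lemma 3.5 over $e$, we get
$$\sum_e\|\nabla u(e)\|_{3/2}^2\le C\,Q(u)=C\operatorname{Var}G.$$
Hence
$$\operatorname{Var}G=\sum_e\mathbf E[\partial_eG\,\nabla u(e)]\le\Big(\sum_e\|\partial_eG\|_3^2\Big)^{1/2}(C\operatorname{Var}G)^{1/2},$$
which is (3.1). For the last assertion, write $\sum_xf_x\varphi_x=\sum_e\nabla(\mathcal Gf)(e)\,\nabla\varphi(e)$. $\square$

## 4. Convergence to the Gaussian free field

Let $\Omega$ be the compact space of Lipschitz functions on $\mathbb Z^d$ modulo constants. Let $\theta_x$ be the shift, $(\theta_x\varphi)_z=\varphi_{x+z}$. By periodic extension, the law $\mu_L$ of setting (T) is a measure on $\Omega$.

We fix a weak limit $\mu$ of $\mu_L$ along a sequence of even integers $L\to\infty$. From now on, $L$ belongs to this sequence, and $\mathbf E$ refers to $\mu$.

For $F\in C_c^\infty(\mathbb R^d;\mathbb R^d)$, let
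$$S_N=N^{-d/2}\sum_{x}\sum_{i=1}^dF_i(x/N)\,\nabla_i\varphi(x).$$
Let $\Pi$ be the orthogonal projection in $L^2(\mathbb R^d;\mathbb R^d)$ on the closure of $\{\nabla g:g\in C_c^\infty\}$. The norm and inner product of this space are denoted $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$.

**Theorem 4.1.** *Let $d\ge2$. There is $\kappa\in(0,\infty)$ such that, for every $F\in C_c^\infty(\mathbb R^d;\mathbb R^d)$, the law of $S_N$ under $\mu$ converges as $N\to\infty$ to the centered normal law with variance $\kappa^{-1}\|\Pi F\|^2$.*

By linearity, the convergence holds jointly for finitely many test functions. In other words, $N^{d/2-1}\varphi_{\lfloor N\cdot\rfloor}$, taken modulo constants, converges to $\kappa^{-1/2}$ times the Gaussian free field.

We will construct tangent fields $v$ for which $-\operatorname{div}v$ is close to $S_N$ and $v\cdot DS_N$ is almost deterministic. Integration by parts will then identify the limit.

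**Lemma 4.2.** *The measure $\mu$ is invariant under all lattice symmetries. It satisfies Lemma 2.3, and it satisfies (3.1) for local $C^1$ functions. For finite $\Lambda$, its conditional law given $\mathcal F_\Lambda$ is uniform on the section over $\Lambda$. Each shift $\theta_{e_i}$ is ergodic.*

*Proof.* The first two sentences follow from weak convergence, since $\varepsilon$-tightness is an open condition. In particular, a.s. no edge is tight.

At a configuration with no tight edge, the section over $\Lambda$ has non-empty interior. The average of a continuous function over the section is therefore continuous at that configuration. So the description of the conditional laws passes to the limit.

For a local $C^1$ function $G$, (3.1) shows that $n^{-1}\sum_{j<n}G\circ\theta_{je_i}$ has variance $O(1/n)$. Such functions are dense in $L^2(\mu)$, and ergodicity follows. $\square$

The definitions of regular functions and tangent fields now apply to $\mu$, with all sites free.

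Let $\rho_x$ be the largest length of a steep path starting at $x$, counting the trivial path. By (3.2), $\rho_x$ has all moments. Give the edge $e$ the weight $\min(1,(1-|\nabla\varphi(e)|)/\varepsilon_1)$, and let $W(\gamma)$ be the total weight of a path $\gamma$. For $b:\mathbb Z^d\to\mathbb R$ with $|\nabla b|\le1$, define
$$\widehat b_x=\inf\{b_y+2W(\gamma):y\in\mathbb Z^d,\ \gamma\text{ is a path from }x\text{ to }y\}.$$

**Lemma 4.3.** *The family $\widehat b$ is a tangent field, and a.s.*
$$\max(\inf b,\;b_x-\rho_x)\le\widehat b_x\le b_x,\qquad|D\widehat b_x|^2\le c_1\rho_x.$$
*If $b$ is constant on $B(x,\rho_x)$, then $\widehat b_x=b_x$ and $D\widehat b_x=0$.*

*Proof.* It suffices to consider self-avoiding paths. One that is longer than $\rho_x$ is not steep, so twice its weight exceeds its length, and it costs more than the trivial path. Hence the infimum is attained by a path of length at most $\rho_x$. This gives the bounds on $\widehat b_x$.

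Along a $z$-segment, the cost of each self-avoiding path is Lipschitz with constant $4/\varepsilon_1$, and so is $\widehat b_x$. Almost surely, $D_z\widehat b_x$ equals the derivative of the cost of a minimizing path, and so vanishes for $z$ off that path. This proves the claims about $D\widehat b_x$.

Finally, a tight edge $\{x,y\}$ has weight zero, so $\widehat b_x=\widehat b_y$ when it is tight. $\square$

For a random vector $\xi=(\xi_y)_{y\in\mathbb Z^d}$, define $\xi^x$ by $\xi^x_y=\xi_{y-x}\circ\theta_x$. A *field of slope $p\in\mathbb R^d$* is a pair $(Z,\xi)$ in which $Z$ is a tangent field, $\xi\in L^2(\mu;\ell^2(\mathbb Z^d))$, and
$$Z_{x+y}=Z_x+Z_y\circ\theta_x,\qquad\mathbf EZ_x=p\cdot x,\qquad DZ_x=\xi^x-\xi. \tag{4.1}$$

Such pairs form a vector space, and every slope occurs. Indeed, Lemma 4.3 with $b_x=x_i$ gives the pair $Z_x=\widehat b_x-\widehat b_0$, $\xi=D\widehat b_0$, which has slope $e_i$. It follows that the infimum of $\mathbf E|\xi|^2$ over fields of slope $p$ is a finite quadratic form in $p$. By lattice symmetry, it is a multiple of $|p|^2$. We define $\kappa$ by
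$$\inf\{\mathbf E|\xi|^2:(Z,\xi)\text{ has slope }p\}=\kappa|p|^2. \tag{4.2}$$

**Lemma 4.4.** *Let $g\in C_c^\infty(\mathbb R^d)$ and $\delta>0$. There are bounded tangent fields $v=v^N$, each vanishing outside a deterministic cube, such that*
$$\limsup_{N\to\infty}Q(v)\le(\kappa+\delta)\|\nabla g\|^2,\qquad v\cdot DS_N\to\langle F,\nabla g\rangle\ \text{ in }L^1(\mu).$$

*Proof.* For each $i$, choose a field $(Z^{(i)},\xi^{(i)})$ of slope $e_i$ with $\mathbf E|\xi^{(i)}|^2\le\kappa+\delta/d$. By (4.2), the matrix $(\mathbf E[\xi^{(i)}\cdot\xi^{(j)}])-\kappa I$ is non-negative definite. Its trace is at most $\delta$. Therefore
$$\mathbf E\Big|\sum_ia_i\xi^{(i)}\Big|^2\le(\kappa+\delta)|a|^2,\qquad a\in\mathbb R^d. \tag{4.3}$$
We write $Z=(Z^{(1)},\dots,Z^{(d)})$, and similarly for $\xi$.

Take an integer $M$ such that $F$ and $g$ are supported in $(-M,M)^d$. Let $\Lambda=\Lambda_{(M+2)N}$, and put
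$$Y_x=Z_x-\frac1{|\Lambda|}\sum_{z\in\Lambda}Z_z,\qquad\bar\xi=\frac1{|\Lambda|}\sum_{z\in\Lambda}\xi^z.$$
Then $DY_x=\xi^x-\bar\xi$.

If $\xi$ has only finitely many non-zero coordinates, then $\xi^z$ and $\xi^{z'}$ are orthogonal for distant $z$ and $z'$. By approximation, $\mathbf E|\bar\xi|^2\to0$ in general.

The $L^1$ ergodic theorem, applied in each coordinate direction, and (4.1) give $\mathbf E|Z_x-x|=o(|x|)$. Hence
$$\max_{x\in\Lambda}\mathbf E|Y_x-x|=o(N). \tag{4.4}$$

Let $b_x=\min(N,\mathbf d(x,\Lambda^c))$ and $\zeta=\widehat b/N$. By Lemma 4.3, $0\le\zeta\le1$, $\zeta=0$ outside $\Lambda$, and $N^2|D\zeta_x|^2\le c_1\rho_x$. If $x\in\Lambda_{MN}$ and $\rho_x<N$, then $\zeta_x=1$ and $D\zeta_x=0$. Define
$$v_x=N^{1-d/2}\,\zeta_x\,g(Y_x/N).$$
When an edge is tight, both $\zeta$ and $Y$ agree at its two endpoints. So $v$ is a tangent field. We have
$$N^{d/2}Dv_x=\zeta_x\nabla g(Y_x/N)\cdot(\xi^x-\bar\xi)+N\,g(Y_x/N)\,D\zeta_x. \tag{4.5}$$

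By (4.4) and the properties of $\zeta$, the bounded random variables
$$\zeta_xg(Y_x/N)-g(x/N),\qquad\zeta_x\nabla g(Y_x/N)-\nabla g(x/N)$$
tend to zero in probability, uniformly in $x\in\Lambda$.

The last term of (4.5) tends to zero in $L^2$, uniformly in $x\in\Lambda$. Indeed, its square is at most $c_2\rho_x$. For $x\in\Lambda_{MN}$ it vanishes unless $\rho_x\ge N$. For the other $x$, the factor $g(Y_x/N)$ tends to zero in probability.

The law of $|\xi^x|^2$ is integrable and does not depend on $x$. Thus (4.5) equals $\nabla g(x/N)\cdot\xi^x$ up to an error that tends to zero in $L^2$, uniformly in $x\in\Lambda$. The bound on $Q(v)$ now follows from (4.3).

For large $N$, the derivative $D_xS_N$ vanishes outside $\Lambda_{MN}$, and
$$D_xS_N=-N^{-1-d/2}\Big(\sum_i\partial_iF_i(x/N)+O(1/N)\Big).$$
Hence $v\cdot DS_N$ converges in $L^1$ to $-\int g\sum_i\partial_iF_i=\langle F,\nabla g\rangle$. $\square$

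We apply (2.2) and Lemma 2.1(ii) on the sections over a cube supporting $v$. Since $\mathbf ES_N=0$, we obtain
$$0\le\mathbf E(S_N+\operatorname{div}v)^2\le\operatorname{Var}S_N-2\,\mathbf E[v\cdot DS_N]+Q(v). \tag{4.6}$$

By (3.1), $\limsup_N\operatorname{Var}S_N\le C\|F\|^2$. Take $F=\nabla g/C$ in (4.6), use Lemma 4.4, and let $\delta\to0$. This shows that
$$\kappa\ge1/C>0.$$

**Lemma 4.5.** $\displaystyle\limsup_{N\to\infty}\operatorname{Var}S_N\le\kappa^{-1}\|\Pi F\|^2$.

*Proof.* Let $\mathbf E_L$ denote expectation under $\mu_L$. For non-zero $k\in(2\pi/L)\mathbb Z^d\cap(-\pi,\pi]^d$, put
$$G_k=\sum_xe^{ik\cdot x}\varphi_x,\qquad s_L(k)=L^{-d}\,\mathbf E_L|G_k|^2,\qquad\omega(k)^2=\sum_j|e^{ik_j}-1|^2,$$
where $x$ runs over the torus. Theorem 3.1 gives $\omega(k)^2s_L(k)\le C$.

*Step 1.* We claim that
$$\limsup_{L\to\infty,\;k\to0}\omega(k)^2s_L(k)\le1/\kappa. \tag{4.7}$$
Consider a sequence of pairs $(L,k)$, with $L\to\infty$ and $k\to0$, along which $\omega(k)^2s_L(k)\to t>0$ and $k/\omega(k)\to p$. Then $|p|=1$. We have to show that $\kappa\le1/t$.

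Apply Lemma 2.2 to the real and imaginary parts of $G_k$, and let $u$ be the resulting complex field. Since $G_k\circ\theta_x=e^{-ik\cdot x}G_k$, uniqueness for the Neumann problem gives $u_x=e^{ik\cdot x}u_0\circ\theta_x$. The identities of Lemma 2.2 become
$$\mathbf E_Lu_0=s_L(k),\qquad\mathbf E_L|Du_0|^2=s_L(k).$$

Put $v=u/(i\omega(k)s_L(k))$, $Z^L_x=v_x-v_0$ and $\xi^L=Dv_0$. Then $Z^L$ is tangent, $\mathbf E_L|\xi^L|^2\to1/t$, and
$$Z^L_{x+y}=Z^L_x+e^{ik\cdot x}Z^L_y\circ\theta_x,\qquad\mathbf E_LZ^L_x\to p\cdot x,\qquad DZ^L_x=e^{ik\cdot x}(\xi^L)^x-\xi^L. \tag{4.8}$$
By Lemma 3.5, $Z^L_x$ is bounded in $L^{3/2}(\mu_L)$ for each fixed $x$.

Pass to a subsequence along which all the measures $Z^L_x\,\mu_L$ and $\xi^L_y\,\mu_L$ converge weakly on $\Omega$. Testing against continuous functions and using Hölder's inequality, we see that the limits have the form $Z_x\,\mu$ and $\xi_y\,\mu$, with
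$$Z_x\in L^{3/2}(\mu),\qquad\mathbf E|\xi|^2\le1/t.$$
The first two relations of (4.1) follow from (4.8).

Let $H$ be a local $C^1$ function that vanishes whenever an edge at $y$ is tight. Integrating by parts on $y$-segments under $\mu_L$, and passing to the limit, we get
$$\mathbf E[Z_x\,D_yH]=-\mathbf E[(\xi^x_y-\xi_y)H].$$
By Lemma 4.2 and Fubini's theorem, $Z_x$ is regular and $DZ_x=\xi^x-\xi$.

Now let $x$ be a neighbor of $y$. Since $Z^L$ is tangent, the identity
$$\mathbf E_L[(Z^L_x-Z^L_y)\,D_yH]=-\mathbf E_L[H\,D_y(Z^L_x-Z^L_y)]$$
holds for a larger class of local $C^1$ functions $H$. It is enough that $H$ vanish whenever an edge at $y$ *other than* $\{x,y\}$ is tight. This identity also passes to the limit. Almost surely, only one edge is tight at each endpoint of a $y$-segment. So $Z_x-Z_y$ vanishes at the endpoints where $\{x,y\}$ is tight, and $Z$ is a tangent field.

The real parts of $Z$ and $\xi$ form a field of slope $p$. By (4.2), $\kappa\le1/t$, which proves (4.7).

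*Step 2.* Let
$$\widehat F_{N,j}(k)=N^{-d/2}\sum_xF_j(x/N)e^{ik\cdot x},\qquad I_N(k)=\omega(k)^{-2}\Big|\sum_j(e^{ik_j}-1)\widehat F_{N,j}(k)\Big|^2.$$
Then $I_N\le|\widehat F_N|^2$. By translation invariance and weak convergence,
$$\operatorname{Var}S_N=\lim_{L\to\infty}L^{-d}\sum_{k\ne0}\omega(k)^2s_L(k)\,I_N(k).$$
Given $\delta>0$, (4.7) provides $k_0>0$, independent of $N$, such that
$$\operatorname{Var}S_N\le\Big(\frac1\kappa+\delta\Big)\int I_N(k)\frac{dk}{(2\pi)^d}+C\int_{|k|>k_0}|\widehat F_N(k)|^2\frac{dk}{(2\pi)^d}.$$
Both integrals are over subsets of $[-\pi,\pi]^d$. Since $F$ is smooth and compactly supported, the second one tends to zero as $N\to\infty$. After the substitution $k\mapsto k/N$, the first one converges to $\|\Pi F\|^2$. Let $\delta\to0$. $\square$

*Proof of Theorem 4.1.* Put $\sigma^2=\kappa^{-1}\|\Pi F\|^2$. Let $v$ be the fields of Lemma 4.4 for some $g$ and $\delta$. By (4.6) and Lemma 4.5,
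$$\limsup_{N\to\infty}\mathbf E(S_N+\operatorname{div}v)^2\le\kappa\|\nabla g-\kappa^{-1}\Pi F\|^2+\delta\|\nabla g\|^2. \tag{4.9}$$

Let $\chi_N(t)=\mathbf Ee^{itS_N}$. By (2.2), applied on sections,
$$\mathbf E[e^{itS_N}\operatorname{div}v]=-it\,\mathbf E[e^{itS_N}\,v\cdot DS_N].$$
Consequently,
$$|\chi_N'(t)+t\sigma^2\chi_N(t)|\le\|S_N+\operatorname{div}v\|_2+|t|\,\mathbf E|v\cdot DS_N-\sigma^2|. \tag{4.10}$$

The left-hand side does not depend on $g$ or $\delta$. We can choose $\nabla g$ arbitrarily close to $\kappa^{-1}\Pi F$ in $L^2$, and $\delta$ arbitrarily small. Then the right-hand side of (4.9) is small, and $\langle F,\nabla g\rangle$ is close to $\sigma^2$. By (4.10) and Lemma 4.4,
$$\chi_N'(t)+t\sigma^2\chi_N(t)\to0$$
uniformly on compact sets. Since $\chi_N(0)=1$, it follows that $\chi_N(t)\to e^{-\sigma^2t^2/2}$ for every $t$. $\square$
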